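\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}{Claim}

\let\leq\leqslant
\let\geq\geqslant
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Var}{Var}

\title{Almost Hamilton cycles in vertex-transitive digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every connected vertex-transitive digraph with $n$ vertices and out-degree $d\geq d_0$ has a directed cycle of length at least $(1-d^{-c})n$, where $c,d_0>0$ are absolute constants. No relation between $d$ and $n$ is assumed. This solves the directed form of Lov\'asz's Hamiltonicity problem, which goes back to Rankin, asymptotically in the degree. Some assumption on the degree is known to be necessary.

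The corresponding results for graphs, due to Christoph, Hunter and Sudakov and to Ma and Zhao, rest on path-packing theorems that are specific to undirected graphs. We instead build long paths by a random process that respects the symmetry of the digraph and is insensitive to each single random choice. We then complete these paths to a connected circulation.
\end{abstract}

\section{Introduction}

A digraph is \emph{vertex-transitive} if its automorphism group acts transitively on its vertices. The basic examples are Cayley digraphs, in which a directed cycle is a way of listing distinct elements of a group by repeatedly multiplying by generators. Symmetry rules out the obvious obstructions to long cycles, such as unbalanced degrees or very small cuts. It does not, however, provide the density or expansion on which most constructions of long cycles depend. How long a cycle symmetry alone can force is an old problem, for graphs as well as for digraphs.

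In this paper we give an asymptotically optimal answer for digraphs of large degree, however large the number of vertices is compared to the degree.

\subsection{Almost Hamilton cycles}

In 1969, Lov\'asz~\cite{lovasz} asked whether all connected vertex-transitive graphs have a Hamilton path. Babai~\cite{babai} proved that they have cycles of length $\Omega(\sqrt n)$, and this bound stood for more than forty years. After several improvements, it was raised to $n^{2/3-o(1)}$ by Buci\'c, Christoph, Pokrovskiy and Steiner~\cite{BCPS}, and then to $n^{1-o(1)}$ by the same authors and by Li and Methuku~\cite{LM-lovasz}. Hamilton cycles were found in the dense case by Christofides, Hladk\'y and M\'ath\'e~\cite{CHM}, and in Cayley graphs of degree $n^{1-\varepsilon}$ by Bedert, Dragani\'c, M\"uyesser and Pavez-Sign\'e~\cite{BDMP}. Christoph, Hunter and Sudakov~\cite{CHS} obtained cycles of length $(1-o(1))n$ whenever the degree is $\omega(\log^3n\log\log n)$. Most recently, Ma and Zhao~\cite{MZ} proved a linear bound for all degrees, and the bound $(1-d^{-1/100})n$ for all large degrees $d$.

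The directed problem is the older one. It was considered by Rankin~\cite{rankin} in the 1940s, in connection with change ringing. Its behavior is also different. Trotter and Erd\H{o}s~\cite{TE} found infinitely many connected vertex-transitive digraphs with no directed Hamilton cycle. Answering a question of Alspach, Buci\'c, Hendrey, Mohar, Steiner and Yepremyan~\cite{BHMSY} showed that a longest directed cycle can miss $(1-o(1))\log n$ vertices, and Li and Methuku~\cite{LM-directed} showed that it can miss as many as $n/12$. To our knowledge, the general lower bounds in the literature are far from linear; see~\cite{BHMSY,LM-directed}. Our main result shows that missing a fixed proportion of the vertices is possible only in bounded degree.

\begin{theorem}\label{thm: main}
There are absolute constants $c>0$ and $d_0$ such that the following holds. Every connected vertex-transitive digraph on $n$ vertices with out-degree $d\geq d_0$ contains a directed cycle of length at least $(1-d^{-c})n$.
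\end{theorem}

In particular, there is a directed cycle of length $(1-o(1))n$ as soon as $d\to\infty$, however slowly. This applies to the Cayley digraph of any finite group with respect to any large generating set. Replacing each edge of a graph by two opposite arcs, we recover the theorem of~\cite{CHS} on vertex-transitive graphs and, with a smaller exponent, the large-degree theorem of~\cite{MZ}. We do not obtain Hamilton cycles.

\subsection{Stable merging}

The proofs in~\cite{CHS} and~\cite{MZ} repeatedly merge paths or cycles, using the path-packing theorems of Gallai and Mader. They depend on the freedom to traverse a path in either direction. In a digraph there is a further obstacle. A directed cycle crosses every cut equally often in both directions. Hence a family of paths whose net flow across a single cut is wrong cannot be completed to a cycle.

We deal with both issues through \emph{stability}. Our paths are produced by a random process which commutes with all automorphisms, and in which resampling the choices made at one vertex changes only a few paths. By the first property, every vertex is as likely to be the start of a path as to be the end of one. By the second property, starts and ends are evenly spread over most large sets. This lets us join almost all paths into much longer ones by short connectors. The new process is again stable, so the step can be repeated for as long as balls grow quickly.

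Eventually the growth slows down, if only because the digraph is finite. From that scale on, a theorem of Tessera and Tointon controls the sizes of balls well enough for the local lemma to control the flow across all cuts at once. A sparse system of junctions then corrects the remaining imbalance, and an Euler tour gives the cycle.

Several ingredients come from earlier work. Paths through a random layering, joined by reserved connectors, appear in~\cite{CHS}. Merging over many scales with summable losses appears in~\cite{MZ}. The work of Tessera and Tointon, random short paths and the local lemma were applied to the Lov\'asz problem in~\cite{LM-lovasz}. Completing a spanning tree to an Eulerian digraph by Hoffman's theorem follows the approach of Asadpour, Goemans, M\k{a}dry, Oveis Gharan and Saberi~\cite{AGMOS} to the asymmetric traveling salesman problem.

\section{Framework and notation}\label{sec: notation}

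Throughout, $D$ is a finite vertex-transitive digraph with vertex set $V$, order $n$ and out-degree $d$, whose underlying graph is connected. There are no loops or parallel arcs, but opposite arcs are allowed. We write $B^+(x,r)$ for the set of vertices reachable from $x$ by a directed path of length at most $r$, and $B^-(x,r)$ for the set of vertices from which $x$ is reachable in this way. \emph{Distance} always refers to the underlying graph, and $B(S,r)$ is the set of vertices within distance $r$ of a vertex or set $S$. Put $\nu(r)=|B^+(x,r)|$ and $\beta(r)=|B(x,r)|$. For $Y\subseteq V$, let $\partial Y$ be the set of all ends of arcs having exactly one end in $Y$. Logarithms are natural.

\subsection{Consequences of symmetry}

A function on $V\times V$ is \emph{invariant} if it is preserved by all automorphisms of $D$. All row and column sums of such a function are equal; this is the finite case of the mass-transport principle. Consequently, its sums over $X\times(V\setminus X)$ and over $(V\setminus X)\times X$ agree for every $X\subseteq V$. It also follows that $|B^-(x,r)|=\nu(r)$, and that the image of a set under a nonempty invariant relation is at least as large as the set.

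A \emph{random geodesic} from $x$ to $y$ is a uniformly random shortest directed path $\gamma(x,y)$ from $x$ to $y$. For every vertex $u$,
\begin{equation}\label{eq: load}
\sum_{x\in V}\ \sum_{y\in B^+(x,r)}\mathbb P\bigl(u\in\gamma(x,y)\bigr)\leq (r+1)\nu(r),
\end{equation}
because the left side does not depend on $u$ and its sum over $u$ is at most $n(r+1)\nu(r)$. The same holds for undirected shortest paths, with $B$ and $\beta$ in place of $B^+$ and $\nu$. The next lemma uses the standard averaging argument of Coulhon and Saloff-Coste~\cite{CSC}.

\begin{lemma}\label{lem: iso}
Let $t\geq1$ be an integer.
\begin{enumerate}[label=(\alph*)]
\item Every $X\subseteq V$ with $|X|\leq\beta(t)/2$ has at least $|X|/(2t)$ out-neighbors outside $X$.
\item For all $a\in V$ and $Y\subseteq V$,
\[
\min\bigl\{|B(a,t)\cap Y|,\,|B(a,t)\setminus Y|\bigr\}\leq 6t\,\frac{\beta(2t)}{\beta(t)}\,|\partial Y\cap B(a,2t)|.
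\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $k$ be the number of these out-neighbors. From each $x\in V$, take a uniformly random shortest undirected path to a uniformly random vertex of $B(x,t)$. Pad it with stationary steps so that it has exactly $t$ steps. Let $P_i(u,u')$ be the expected number of paths whose $i$th step goes from $u$ to $u'$. Then $P_i$ is invariant with row sums $1$. Write $P_i=P'+P''$, where $P'$ is the restriction of $P_i$ to the arcs of $D$, and let $\alpha$ be the row sum of $P'$. The $P'$-mass leaving $X$ is at most $\alpha k$. The $P''$-mass leaving $X$ equals the $P''$-mass entering $X$. The latter is carried by reversed arcs, so it is at most $(1-\alpha)k$. A path starting in $X$ ends outside $X$ with probability at least $1/2$. Hence $|X|/2\leq tk$.

For (b), let $\mu$ denote the minimum. There are at least $\mu\beta(t)/2$ pairs in $B(a,t)$ with first vertex in $Y$ and second vertex outside $Y$. Every shortest undirected path joining such a pair meets $\partial Y\cap B(a,2t)$. Now apply the undirected version of~\eqref{eq: load} with $r=2t$.
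\end{proof}

All our random objects are functions of independent variables $(\omega_x)_{x\in V}$. The automorphisms of $D$ act on this probability space, carrying $\omega_x$ to the variable of the image of $x$ and preserving the measure. A construction is \emph{equivariant} if it commutes with this action. The following lemma turns stability into concentration.

\begin{lemma}\label{lem: variance}
Suppose that every vertex $x$ is equivariantly assigned a state $\sigma_x$. Let $\Delta_o$ be the set of vertices whose state changes when $\omega_o$ is resampled. Then, for every $W\subseteq V$ and all deterministic functions $\varphi_x$ with values in $[0,2]$,
\[
\Var\Bigl(\sum_{x\in W}\varphi_x(\sigma_x)\Bigr)\leq 2|W|\cdot\E|\Delta_o|^2.
\]
\end{lemma}

\begin{proof}
By the Efron--Stein inequality, the variance is at most
\[
2\sum_{o\in V}\E|\Delta_o\cap W|^2\leq 2\sum_{x\in W}\sum_{o\in V}\E\bigl[|\Delta_o|\one_{x\in\Delta_o}\bigr].
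\]
The last summand is an invariant function of $(o,x)$ with row sums $\E|\Delta_o|^2$.
\end{proof}

\subsection{Tools}

We use the following weak form of a theorem of Tessera and Tointon~\cite[Corollary~1.5]{TT}. It builds on the structure theory of approximate groups of Breuillard, Green and Tao~\cite{BGT}.

\begin{theorem}\label{thm: TT}
For every integer $q\geq2$ there are $t_0$ and $A$ such that the following holds for the ball sizes $\beta$ of any connected vertex-transitive graph. If $\beta(t)\leq t^q$ for some integer $t\geq t_0$, then $\beta(t')\leq A(t'/t)^{q^2}\beta(t)$ for all $t'\geq t$.
\end{theorem}

Besides Chernoff's bound, we need four other standard results.

\begin{itemize}
\item \emph{The local lemma} (see~\cite{AS}). Consider finitely many events determined by independent variables. Suppose that, for each event, the probabilities of all events sharing a variable with it, itself included, sum to at most $1/4$. Then with positive probability none of the events occurs.
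\item \emph{The matrix Bernstein inequality}~\cite{tropp}. Suppose that a $k\times k$ matrix has independent centered entries in $[-1,1]$, and that the variances in each row and in each column sum to at most $\sigma^2$. Then its operator norm exceeds $t$ with probability at most $2k\exp(-t^2/(2\sigma^2+t))$.
\item \emph{Win's theorem}~\cite{win}. Let $k\geq3$ and let $G$ be connected. If $G-S$ has at most $(k-2)|S|+2$ components for every $S\subseteq V(G)$, then $G$ has a spanning tree of maximum degree at most $k$.
\item \emph{Hoffman's theorem} (see~\cite{schrijver}). Let some arcs of a directed multigraph be mandatory. Suppose that, for every vertex set $X$, the number of mandatory arcs entering $X$ is at most the number of all arcs leaving $X$. Then some set of arcs containing the mandatory ones has equal in- and out-degree at every vertex.
\end{itemize}

\subsection{Choosing the scales}

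Fix a sufficiently small absolute constant $\eta>0$, and assume from now on that $d$ is sufficiently large in terms of $\eta$. Constants in $O(\cdot)$ may depend on $\eta$. Set
\[
L_0=r_0=1,\qquad \Lambda_0=\lfloor d^\eta\rfloor,\qquad L_{j+1}=\Lambda_jL_j\quad(j\geq0),\qquad \Lambda_j=r_j=\lceil L_j^\eta\rceil\quad(j\geq1).
\]
In step $j$ we will join walks of length about $L_j$ in groups of $\Lambda_j$, using connectors of length at most $r_j$. The next lemma tells us when to stop.

\begin{lemma}\label{lem: scales}
There are integers $R$ and $J\geq2$ such that, with $L=L_J$, $\rho=R^{-1000}$ and $s=\lceil\rho L\rceil$, the following hold.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} For $0\leq j<J$ we have $r_j\leq R$ and $\nu(r_j)\geq L_{j+1}^{1000}$. In particular, $\nu(R)\geq L^{1000}$.
\item\label{S2} $R\geq d^{\eta/2000}$, $L\geq\max\{L_1^{100},R^{2000}\}$ and $\beta(100L)\leq R^{O(1)}$.
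\item\label{S3} $\beta(100R)\leq R\nu(R)$, and $\beta(2t)=O(\beta(t))$ for all $t\geq R$.
\item\label{S4} $\beta(100L)\leq\beta(s)^{3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $D$ is finite, there is a least $h$ with $\nu(r_h)<L_{h+1}^{1000}$. Put $R=r_h$. As $\nu(1)>d$, we have $h\geq1$ and $d<\nu(R)\leq L_h^{2000}\leq R^{2000/\eta}$.

Let $t=\lfloor R/\log^2R\rfloor$. If $\nu(R)\leq\beta(t)/2$, then Lemma~\ref{lem: iso}(a) gives $\nu(R)\geq(1+1/(2t))^R>R^{2000/\eta}$, which is false. Hence $\beta(t)\leq2\nu(R)\leq t^q$, where $q=\lceil4000/\eta\rceil$. Theorem~\ref{thm: TT} now gives
\[
\beta(100R)\leq(\log R)^{O(1)}\nu(R)\qquad\text{and}\qquad\beta(t')\leq (t')^{q^2+1}\quad\text{for all }t'\geq R.
\]
A second application of the theorem, at radius $t'$ and with exponent $q^2+1$, completes the proof of~\ref{S3}. Moreover, \ref{S1} and~\ref{S2} hold for every $J\leq h$ with $L_J\geq L_h^{1/2}$, and every such $J$ is at least $2$.

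It remains to arrange~\ref{S4}. For each integer $0\leq i<1/(3000\eta)$, put $x_i=L_h^{1/2}R^{1002i}$, and note that $L_1\leq x_i\leq L_h/R$. Since $L_{j+1}\leq RL_j$ for $1\leq j<h$, there is an admissible $J$ with $x_i\leq L_J\leq Rx_i$. The corresponding intervals $[s,100L]$ are disjoint for different $i$, and they all lie above $R$. If \ref{S4} failed for each of them, we would get
\[
2(q^2+1)\log L_h\geq\log\beta(100L_h)\geq(3/2)^{1/(3000\eta)}\log\beta(R)\geq(3/2)^{1/(3000\eta)}\log L_h.
\]
This is impossible for small $\eta$.
\end{proof}

For the rest of the paper we fix these parameters, and we put $\nu=\nu(R)$ and $m=R^{100}$. We will often use that balls of radius at most $100R$ have at most $R\nu$ vertices.

Write $x\Rightarrow y$ if $|B^+(x,R)\cap B^-(y,R)|\geq\nu/R$. For fixed $x$, the sizes of these intersections sum to $\nu^2$, and at most $R\nu$ of them are nonzero. Thus $\Rightarrow$ is a nonempty invariant relation. Let $\Phi$ be the set of pairs $(z,z')$ of distinct vertices with $|B^+(z,4R)\cap B^-(z',4R)|\geq\nu/R$. Directly from the definitions,
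\begin{equation}\label{eq: fat}
\text{if $x\in B^+(u,R+1)$ and $x\Rightarrow y$, then }\ \bigl\{(z,z')\in B^-(u,R)\times B^+(y,R):z\neq z'\bigr\}\subseteq\Phi.
\end{equation}
In particular, the in- and out-degrees of $\Phi$ lie between $\nu-1$ and $R\nu$.

\section{A random network of connectors}\label{sec: network}

In this section we choose all potential connectors, which we call \emph{roads}. Every road is a directed path in $D$, and it has a \emph{level} and two \emph{terminals}. Roads of higher level are longer but much sparser, so we can afford to give them priority over roads of lower level. All random choices below are independent.

\medskip\noindent\textbf{Ports and hubs.}
Each vertex receives one type. For $1\leq j\leq J$, it is a \emph{$j$-start} with probability $2/L_j$ and a \emph{$j$-end} with probability $2/L_j$. It is \emph{spare} with probability $\rho-4/L$. Otherwise it is \emph{ordinary}, and then it counts as both a $0$-start and a $0$-end. The $j$-starts and $j$-ends are the \emph{$j$-ports}. The spare vertices and the $J$-ports are the \emph{hubs}. Thus a vertex is a hub with probability $\rho$.

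\medskip\noindent\textbf{Roads of level $j<J$.}
The \emph{sources} of level $j$ are the $j$-ends and the $(j+1)$-starts. The \emph{targets} of level $j$ are the $j$-starts and the $(j+1)$-ends. For every source $x$ and every target $y\in B^+(x,r_j)\setminus\{x\}$, with probability
\[
p_j=\Lambda_j^{20}L_j/\nu(r_j)
\]
we create a road along a random geodesic from $x$ to $y$. Its terminals are $x$ and $y$. It also receives a uniformly random \emph{time} in $\{1,\ldots,\Lambda_j^{40}\}$. Roads of level $0$ are single arcs.

A vertex is a source of level $j$ with probability at most $4/L_j$, and likewise for targets. Hence a given source or target has at most $4\Lambda_j^{20}$ roads of level $j$ in that role in expectation. The expected total number of roads of level $j$ is at most $16\Lambda_j^{20}n/L_j$.

\medskip\noindent\textbf{Roads of level $J$.}
Every pair of hubs $(z,z')\in\Phi$ becomes a \emph{link} from $z$ to $z'$ with probability $p=m/(\rho\nu)$. Each link $e=(z,z')$ receives a uniformly random \emph{waypoint} $w_e\in B^+(z,4R)\cap B^-(z',4R)$. At each hub $z$ we create the following roads, along random geodesics.
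\begin{itemize}
\item For every link $e$ entering $z$ and every link $f$ leaving $z$, a \emph{transit road} from $w_e$ to $w_f$. Its terminals are the links $e$ and $f$.
\item If $z$ is a $J$-end, an \emph{access road} from $z$ to $w_f$ for every link $f$ leaving $z$. If $z$ is a $J$-start, an access road from $w_e$ to $z$ for every link $e$ entering $z$. The terminals of an access road are $z$ and the link.
\end{itemize}
These roads have length at most $8R$ and lie in $B(z,12R)$. Given the types and the links, a waypoint takes any particular value with probability at most $R/\nu$. So, by~\eqref{eq: load}, a given transit road contains a given vertex with conditional probability at most
\begin{equation}\label{eq: spread}
(R/\nu)^2(8R+1)\nu(8R)\leq 9R^4/\nu.
\end{equation}

\medskip\noindent\textbf{Conflicts.}
Two roads \emph{clash} if they have a common vertex but no common terminal. A hub is \emph{faulty} if one of its transit roads clashes with a transit road. The following objects are \emph{dead}:
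\begin{itemize}
\item a road of level $j<J$ that has the same source or the same target as another road with the same level and time;
\item a road of level $j$, where $1\leq j<J$, that clashes with a road of level at least $j$;
\item a $0$-port or $1$-port lying on a road of positive level of which it is not a terminal;
\item a $J$-port that is faulty, or that has an access road clashing with a road of level $J$.
\end{itemize}
All other ports, and all other roads of level below $J$, are \emph{alive}.

Finally, for each $j<J$, every vertex receives a uniformly random \emph{$j$-label} in $\{1,\ldots,\Lambda_j\}$. To fit the setting of Section~\ref{sec: notation}, we make all choices in advance. The variable $\omega_x$ records the type and labels of $x$, and the choices for all potential links and lower-level roads starting at $x$. It also records a random geodesic for every potential road of level $J$ at $x$ and every possible position of its waypoints. The whole construction is equivariant.

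\begin{lemma}\label{lem: dead}
Conditioned on being present, a road of level $j<J$ is dead with probability at most $\Lambda_j^{-7}$. Conditioned on its type, a port is dead with probability at most $2L_1^{-1/2}+R^{-1}$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a road or a port; we regard a port as its own terminal. If $\gamma$ is a port, condition on its type. If $\gamma$ is a road, condition on its presence and its route. This forces at most three vertices to be hubs, and it forces no links other than terminals of $\gamma$. Fix a vertex $u$. We bound the expected number of roads through $u$ that have no terminal in common with $\gamma$.

\emph{Level $i$ with $1\leq i<J$.} This case is needed only when $\gamma$ is a port or has level below $J$. The roads in question are then independent of the conditioning. By~\eqref{eq: load}, the expectation is at most $16\Lambda_i^{20}(r_i+1)/L_i\leq L_i^{-1/2}$.

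\emph{Transit roads.} The expected number of transit roads at hubs in $B(u,12R)$ is $O(\rho R\nu\cdot m^2R^2)$. The waypoints of those that we count have not been exposed. By~\eqref{eq: spread}, the expectation is $O(\rho m^2R^7)\leq R^{-750}$. This remains true if we also condition on the type of the hub of $\gamma$.

\emph{Access roads.} A vertex that is not a terminal of $\gamma$ is a $J$-port with conditional probability at most $4/(\rho L)$. If it is one, it has $O(mR)$ links in expectation. By~\eqref{eq: load} and~\ref{S2}, the expectation is at most
\[
\frac{4}{\rho L}\cdot O(mR)\cdot\frac R\nu\cdot(4R+1)\nu(4R)\leq R^{-750}.
\]

A road of level $j<J$ has a conflict of times with probability at most $8\Lambda_j^{-20}$. For $j\geq1$, it clashes with a road of level at least $j$ with probability at most $(r_j+1)(2L_j^{-1/2}+2R^{-750})\leq\Lambda_j^{-8}$. This proves the first assertion. The bound for $0$-ports and $1$-ports follows by taking $u=\gamma$. A $J$-port has $O(m^2R^2)$ transit and access roads in expectation, each with at most $8R+1$ vertices. It is therefore dead with probability at most $R^{-500}$.
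\end{proof}

For sets of hubs $A$ and $A'$, let $e(A,A')$ be the number of links from $A$ to $A'$. Two hubs are \emph{neighbors} if a link joins them. Call a vertex $x$ \emph{typical} if the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} Each of the sets $B^+(x,R)$, $B(x,100R)$ and $B^+(x,R)\cap B^-(y,R)$, for $x\Rightarrow y$, contains between half and twice its expected number of hubs. Also, $B(x,R)$ contains at most $8\beta(R)/L$ of the $J$-ports.
\item\label{T2} If $x$ is a hub, then the numbers of links entering and leaving $x$ both lie in $[m/4,4mR]$.
\item\label{T3} All sets of hubs $A,A'\subseteq B(x,100R)$ satisfy $\bigl|e(A,A')-p|\Phi\cap(A\times A')|\bigr|\leq m^{2/3}\sqrt{|A||A'|}$.
\item\label{T4} If $x$ is a hub, then it has at most $R$ faulty neighbors.
\end{enumerate}
This event depends only on the variables in $B(x,100R)$.

\begin{lemma}\label{lem: typical}
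Each vertex is typical with probability at least $1-e^{-\sqrt R}$.
\end{lemma}

\begin{proof}
By Chernoff's bound and a union bound over $R^{O(1)}$ events, \ref{T1} and~\ref{T2} hold at all vertices of $B(x,100R)$ with probability at least $1-e^{-R}$.

For~\ref{T3}, condition on types satisfying~\ref{T1}. Apply the matrix Bernstein inequality to the centered adjacency matrix of the links inside $B(x,100R)$, with $\sigma^2=2mR$ and $t=m^{2/3}$. The failure probability is again at most $e^{-R}$.

For~\ref{T4}, condition on types and links satisfying~\ref{T1} and~\ref{T2} throughout $B(x,100R)$. A \emph{witness} for a faulty hub $z$ is a clashing pair $(\gamma,\gamma')$ of transit roads, with $\gamma$ at $z$. The four links of a witness have at most six ends. Suppose that $x$ has more than $R$ faulty neighbors, and let $k=\lfloor R/10\rfloor$. We can then greedily choose neighbors $z_1,\ldots,z_k$ with witnesses $(\gamma_i,\gamma_i')$, so that $z_i$ is not an end of any link of an earlier witness.

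Both links of $\gamma_i$ are incident with $z_i$. Hence, for a fixed sequence of this form, the route of $\gamma_i$ is independent of the routes of $\gamma_i'$ and of all earlier witnesses taken together. By~\eqref{eq: spread}, all $k$ pairs intersect with probability at most $O(R^5/\nu)^k$. There are $O(mR)$ choices for $z_i$, then $O(m^2R^2)$ for $\gamma_i$, and $O(\rho R\nu\cdot m^2R^2)$ for $\gamma_i'$. So~\ref{T4} fails with probability at most $O(\rho m^5R^{11})^k\leq e^{-R}$.
\end{proof}

\section{Building long walks}\label{sec: walks}

We now use the roads of level below $J$ to define families $\cP_0,\ldots,\cP_J$ of directed walks. Each member of $\cP_j$ runs from an alive $j$-start to an alive $j$-end. It is a concatenation of alive roads of levels below $j$, and it contains exactly $L_j$ alive ordinary vertices. No port is used twice in $\cP_j$ as an end of a walk or as a point where two roads are joined. In particular, $|\cP_j|\leq n/L_j$.

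Let $\cP_0$ consist of the alive ordinary vertices, viewed as trivial walks. Given $\cP_j$ with $j<J$, we perform \emph{step $j$} as follows.
\begin{enumerate}
\item The \emph{rank} of a walk in $\cP_j$ is the $j$-label of its first vertex. We add the alive $(j+1)$-starts as trivial walks of rank $0$, and the alive $(j+1)$-ends as trivial walks of rank $\Lambda_j+1$.
\item An alive road of level $j$ is \emph{eligible} if, for some $i$, it runs from the last vertex of a walk of rank $i$ to the first vertex of a walk of rank $i+1$.
\item We go through the eligible roads in order of time. We \emph{select} a road unless a road with the same source or the same target has already been selected. Alive roads with equal times have distinct sources and distinct targets, so ties do not matter.
\item The selected roads join the ranked walks into chains. The chains containing all ranks $0,\ldots,\Lambda_j+1$ form $\cP_{j+1}$.
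\end{enumerate}

If $\ell_j$ is the maximum length of a walk in $\cP_j$, then $\ell_1\leq L_1+1$ and $\ell_{j+1}\leq\Lambda_j\ell_j+(\Lambda_j+1)r_j$. Hence $\ell_j<2L_j$.

The construction is local. Whether a port or road is alive is determined within distance $100R$ of it. Step $j$ increases the radius of dependence by at most $r_j(\Lambda_j^{40}+2)+4L_{j+1}$. By~\ref{S2}, the walks of $\cP_J$ through a vertex $x$ are therefore determined by the variables in $B(x,10L)$.

The next lemma is the stability property described in the introduction. We say that an object \emph{differs} between two outcomes if it occurs in exactly one of them. Here a road includes its terminals, route and time, a port includes its type, and a walk is identified with its sequence of ports and roads.

\begin{lemma}\label{lem: stable}
Resample one variable $\omega_o$. There is a random variable $N$ with $\E N^2\leq L_1^{42}$ such that the following holds for each $j<J$. At most $NL_{j+1}^{83}$ ranked walks and selected roads of step $j$ differ between the two outcomes, and at most $NL_{j+1}^{83}$ members of $\cP_{j+1}$ differ.
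\end{lemma}

\begin{proof}
Let $N-1$ be the total number of vertices on differing roads of all levels, counted with multiplicity. A differing road of level $i<J$ has $o$ as a terminal. The contribution of level $0$ to $N$ has $L^2$-norm $O(L_1^{20})$. For $1\leq i<J$, the vertex $o$ is a source or target of level $i$ with probability $O(1/L_i)$, so the contribution has $L^2$-norm $O(L_i^{-1/2}\Lambda_i^{21})$. A differing road of level $J$ has a link at $o$ as a terminal. This requires $o$ to be a hub, and the contribution has $L^2$-norm $O(\rho^{1/2}m^2R^3)$. Summing these norms gives $\E N^2\leq L_1^{42}$.

\begin{claim}\label{clm: alive}
At most $4N\Lambda_j^{40}$ alive roads of level $j$ differ, and at most $6N$ alive ports differ.
\end{claim}

\begin{proof}
Consider a road of level $j$ that is present in both outcomes but alive in only one. It has a conflict of times with a differing road, or else $j\geq1$ and it meets a differing road. Each differing road has a conflict of times with at most two roads that are alive in the other outcome. For $j\geq1$, the alive roads of level $j$ through a given vertex pairwise share a terminal. No vertex is both a source and a target of level $j$, so these roads all share one terminal. Their times are therefore distinct, and there are at most $\Lambda_j^{40}$ of them. This proves the first bound.

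Now consider a port other than $o$ that is alive in only one outcome. If it is a $0$-port or $1$-port, it lies on a differing road. If it is a $J$-port, then one of its roads of level $J$ either differs, or is present in both outcomes and meets a differing road. Roads of level $J$ at distinct alive $J$-ports do not clash, so two such roads through the same vertex share a link. Hence at most three alive $J$-ports have such a road through a given vertex. The second bound follows.
\end{proof}

The following property of greedy matchings is folklore.

\begin{claim}\label{clm: greedy}
Apply the selection rule to any set of alive roads of level $j$. Removing one road from this set changes at most $2\Lambda_j^{40}$ of the selected roads.
\end{claim}

\begin{proof}
View the roads as edges of a bipartite graph between sources and targets. After each time, let $U$ be the set of vertices of this graph that are covered in exactly one of the two runs. Just after the time of the removed road, $|U|\leq2$. A later road that is selected in only one run has an end that was covered only in the other run. That end leaves $U$, and at most one vertex enters $U$. Thus $|U|\leq2$ throughout. Roads with the same time are disjoint in the bipartite graph, so at each time at most two roads are treated differently.
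\end{proof}

Let $k_j$ be the number of differing members of $\cP_j$, so that $k_0\leq6N$. By Claim~\ref{clm: alive}, and allowing for a new label at $o$, at most $k_j+8N$ ranked walks differ. The ends of a ranked walk belong to at most $2\Lambda_j^{40}$ eligible roads. Hence at most $20\Lambda_j^{40}(k_j+N)$ eligible roads differ. We pass from one set of eligible roads to the other through their intersection. By Claim~\ref{clm: greedy}, at most $40\Lambda_j^{80}(k_j+N)$ selected roads differ.

So at most $\Lambda_j^{81}(k_j+N)$ ranked walks and selected roads differ in total. Every differing member of $\cP_{j+1}$ contains one of them, and each of them lies in one chain. Thus $k_{j+1}\leq\Lambda_j^{81}(k_j+N)$. Induction gives $k_j+N\leq7NL_j^{82}$, and the lemma follows.
\end{proof}

We use stability to show that the selection rule leaves few walks unmatched.

\begin{lemma}\label{lem: cover}
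We have $L\cdot\E|\cP_J|\geq(1-d^{-\eta^2/2})n$.
\end{lemma}

\begin{proof}
Fix $j<J$, and write $\Lambda=\Lambda_j$, $r=r_j$ and $\delta=1/(\Lambda^3L_j)$. For $0\leq i\leq\Lambda$, let $A_i$ be the set of last vertices of walks of rank $i$ at which no selected road starts. Let $A_i'$ be the set of first vertices of walks of rank $i+1$ at which no selected road ends. These two sets are disjoint, and every road of level $j$ from $A_i$ to $A_i'$ is dead.

\begin{claim}\label{clm: unmatched}
For each $i$ we have $\min\{\E|A_i|,\E|A_i'|\}\leq\delta n$.
\end{claim}

\begin{proof}
Suppose not. By equivariance, every vertex lies in $A_i$ with probability more than $\delta$, and likewise for $A_i'$. By Lemmas~\ref{lem: variance} and~\ref{lem: stable}, the variance of $|A_i'\cap B^+(x,r)|$ is at most $L_{j+1}^{220}\nu(r)$. Let $\Pi(A,A')$ count the pairs $(x,y)\in A\times A'$ with $y\in B^+(x,r)$. The Cauchy--Schwarz inequality gives
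\[
\E\,\Pi(A_i,A_i')=\sum_{x\in V}\E\bigl[\one_{x\in A_i}|A_i'\cap B^+(x,r)|\bigr]\geq n\Bigl(\delta^2\nu(r)-L_{j+1}^{110}\sqrt{\nu(r)}\Bigr)\geq\frac{\delta^2\nu(r)n}2,
\]
where we used $\delta\geq L_{j+1}^{-3}$ and~\ref{S1}.

The sets $A_i$ and $A_i'$ depend on the roads, so we pass from pairs to roads uniformly over all sets. Condition on the types. Let $A$ be a fixed set of sources and $A'$ a fixed set of targets disjoint from it. The number $e_j(A,A')$ of roads of level $j$ from $A$ to $A'$ has distribution $\operatorname{Bin}(\Pi(A,A'),p_j)$. Therefore $\exp\bigl(p_j\Pi(A,A')/2-e_j(A,A')\bigr)$ has expectation at most $1$. By Jensen's inequality, the expected maximum of $p_j\Pi(A,A')/2-e_j(A,A')$ over all such pairs is at most the logarithm of the number of pairs. This logarithm is at most the number of sources plus the number of targets. Averaging over the types, we get
\[
\E\,e_j(A_i,A_i')\geq\frac{p_j\delta^2\nu(r)n}4-\frac{8n}{L_j}=\Bigl(\frac{\Lambda^{14}}4-8\Bigr)\frac n{L_j}.
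\]
By Lemma~\ref{lem: dead}, however, the expected number of dead roads of level $j$ is at most $16\Lambda^{13}n/L_j$. This is a contradiction.
\end{proof}

Each of the ranks $1,\ldots,\Lambda$ has $\E|\cP_j|/\Lambda\leq n/L_{j+1}$ walks in expectation. By Lemma~\ref{lem: dead}, each of the ranks $0$ and $\Lambda+1$ has at least $n/L_{j+1}$. The selected roads form matchings between consecutive ranks. Hence $\E|A_0'|\leq\E|A_0|$, and $\E|A_i|\leq\E|A_i'|$ for $i\geq1$.

A chain that contains a walk of rank $1$ but is not in $\cP_{j+1}$ starts in $A_0'$ or ends in one of $A_1,\ldots,A_\Lambda$. Claim~\ref{clm: unmatched} thus gives $\E|\cP_{j+1}|\geq\E|\cP_j|/\Lambda-(\Lambda+1)\delta n$, and so
\[
L_{j+1}\E|\cP_{j+1}|\geq L_j\E|\cP_j|-2n/\Lambda_j.
\]
By Lemma~\ref{lem: dead}, $\E|\cP_0|\geq(1-3L_1^{-1/2}-2/R)n$. Since $\sum_j1/\Lambda_j=O(d^{-\eta^2})$, the lemma follows.
\end{proof}

\section{Closing the cycle}\label{sec: closing}

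It remains to join the walks of $\cP_J$ through the hubs. We first fix an outcome that behaves well everywhere. We then compare, for each set of hubs, the number of links leaving it with the net number of walks entering it.

\subsection{Fixing the outcome}

Let $\mathcal A\subseteq V$ be a maximal set with pairwise distances greater than $2s$. Assign each vertex to a nearest member of $\mathcal A$. This partitions $V$ into \emph{cells} $Q_a$, $a\in\mathcal A$, with $B(a,s)\subseteq Q_a\subseteq B(a,2s)$. By~\ref{S3}, every ball of radius $20s$ contains $O(1)$ members of $\mathcal A$. In particular, each cell is joined by arcs to $O(1)$ other cells.

Let $f(a,a')$ be the number of steps from $Q_a$ to $Q_{a'}$ made by the walks of $\cP_J$. Let $c(a)$ be the number of alive ordinary vertices of $Q_a$ on these walks. Call $a$ \emph{balanced} if $c(a)$ and all the numbers $f(a,a')$ are within $\beta(s)/L$ of their expectations.

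\begin{lemma}\label{lem: outcome}
With positive probability, every vertex is typical and every $a\in\mathcal A$ is balanced.
\end{lemma}

\begin{proof}
Let the state of a vertex be the set of walks of $\cP_J$ through it. These walks have at most $2L$ vertices, so Lemma~\ref{lem: stable} gives $\E|\Delta_o|^2\leq L^{220}$. The roads used by $\cP_J$ do not clash, so each vertex lies on at most two of them. Lemma~\ref{lem: variance} therefore applies to $c(a)$ and $f(a,a')$. By Chebyshev's inequality, $a$ is unbalanced with probability $O(L^{222}/\beta(s))$.

Each event that we wish to avoid depends only on the variables within distance $12L$ of its vertex. By~\ref{S4}, a ball of radius $24L$ contains at most $\beta(100L)/\beta(s)\leq\beta(s)^{1/2}$ members of $\mathcal A$. Using Lemma~\ref{lem: typical}, the sum in the local lemma is at most
\[
O\bigl(L^{222}\beta(s)^{-1/2}\bigr)+\beta(100L)e^{-\sqrt R}.
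\]
This is less than $1/4$, since $\beta(s)\geq\nu\geq L^{1000}$ and $\beta(100L)\leq R^{O(1)}$.
\end{proof}

Fix such an outcome from now on. There are at most $n/\beta(s)$ cells. By Lemma~\ref{lem: cover}, the number of alive ordinary vertices on the walks of $\cP_J$ is thus at least
\begin{equation}\label{eq: count}
\bigl(1-d^{-\eta^2/2}-1/L\bigr)n\geq\bigl(1-d^{-\eta^2/3}\bigr)n.
\end{equation}
Let $H$ be the set of hubs that are not faulty. It contains both ends of every walk in $\cP_J$.

\subsection{Cuts in the digraph of links}

The following lemma says that a set of hubs with few outgoing links is close to a vertex set with small boundary in $D$. Nothing is assumed about the incoming links.

\begin{lemma}\label{lem: cut}
Let $X\subseteq H$ and $t=e(X,H\setminus X)$. There is a set $Y\subseteq V$ such that
\[
|E|+|E'|+\rho|\partial Y|\leq R^{-75}t,
\]
where $E=X\triangle(Y\cap H)$ and $E'$ is the set of hubs in $B(\partial Y,8R)$.
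\end{lemma}

\begin{proof}
Put $M=\rho\nu$ and $\theta=R^{-10}$, so that $p=m/M$. For any $x$, count the links leaving the faulty hubs in $B(x,50R)$. By~\ref{T1}, \ref{T2} and~\ref{T4}, there are at most $2RM\cdot R/(m/4)\leq\theta M$ such hubs. Define
\[
Y=\{u\in V:|X\cap B^-(u,R)|\geq\theta M\}.
\]
Call $u$ a \emph{leak} if at least $\theta^2mM/2$ links from $X$ to $H\setminus X$ have both ends in $B(u,5R)$. Let $K$ be the set of leaks. By double counting,
\begin{equation}\label{eq: leaks}
|B(K,50R)|\leq\frac{t\beta(55R)}{\theta^2mM/2}\leq\frac{2R^{21}t}{m\rho}.
\end{equation}
We first show that, away from leaks, membership in $Y$ propagates forward.

\begin{claim}\label{clm: forward}
Let $u\in Y\setminus K$, $x\in B^+(u,R+1)$ and $x\Rightarrow y$. Then $B^+(y,R)$ contains fewer than $\theta M$ hubs of $H\setminus X$, and every $w$ with $y\Rightarrow w$ lies in $Y$.
\end{claim}

\begin{proof}
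Let $A=X\cap B^-(u,R)$ and $A'=(H\setminus X)\cap B^+(y,R)$. Both sets lie in $B(u,5R)$, and $A\times A'\subseteq\Phi$ by~\eqref{eq: fat}. If $|A'|\geq\theta M$, then~\ref{T3} gives $e(A,A')\geq\theta M(\theta m-m^{2/3})\geq\theta^2mM/2$. This is impossible, since $u$ is not a leak.

By~\ref{T1}, the set $B^+(y,R)\cap B^-(w,R)$ contains at least $M/(2R)$ hubs. At most $\theta M$ of them are faulty and fewer than $\theta M$ lie in $A'$. So at least $\theta M$ lie in $X$, and $w\in Y$.
\end{proof}

Next we use symmetry to control the boundary of $Y$ in both directions. Put $Z=K\cup\partial Y$.

\begin{claim}\label{clm: boundary}
We have $|B(Z,40R)|\leq R^{24}t/(m\rho)$.
\end{claim}

\begin{proof}
Write $u\leadsto w$ if there are $x\in B^+(u,R+1)$ and $y$ with $x\Rightarrow y\Rightarrow w$. Such vertices $u,w$ are at distance at most $6R$. By Claim~\ref{clm: forward}, if $u\in Y\setminus K$ and $u\leadsto w$, then $w\in Y$.

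Let $\Psi$ be the set of pairs $(u,w)$ such that $u\leadsto u'\leadsto w$ for some $u'$. If $(u,w)\in\Psi$ leaves $Y$, then $u$ or $u'$ is a leak. So at most $R\nu|B(K,6R)|$ pairs of $\Psi$ leave $Y$. As $\Psi$ is invariant, the same bound holds for the pairs entering $Y$.

Consider a vertex $z\in\partial Y\setminus B(K,7R)$. Let $(z_1,z_2)$ be an arc at $z$ with one end $z^+\in Y$ and the other end $z^-\notin Y$. Let $W$ be the set of all $w$ such that $x\Rightarrow y\Rightarrow w$ for some $x\in B^+(z_2,R)$ and some $y$. Then $|W|\geq\nu$, and both $z_1\leadsto w$ and $z_2\leadsto w$ hold for all $w\in W$. Since $z^+\in Y\setminus K$, we have $W\subseteq Y$. By invariance of $\leadsto$, at least $\nu$ vertices $u$ satisfy $u\leadsto z^-$. None of them is a leak, so none lies in $Y$. We have found $\nu^2$ pairs $(u,w)\in\Psi$ that enter $Y$ and have $u\in B(z,7R)$.

By double counting, the number of vertices within distance $40R$ of such a vertex $z$ is at most
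\[
\beta(47R)\cdot R\nu|B(K,6R)|/\nu^2\leq R^2|B(K,6R)|.
\]
All other vertices of $B(Z,40R)$ lie in $B(K,47R)$. The claim now follows from~\eqref{eq: leaks}.
\end{proof}

Every hub in $B(Z,39R)$ lies in $B^+(x,R)$ for $\nu$ vertices $x\in B(Z,40R)$. By~\ref{T1} and Claim~\ref{clm: boundary}, there are at most $2R^{24}t/m$ such hubs. This bounds $|E'|$, and Claim~\ref{clm: boundary} also gives $\rho|\partial Y|\leq R^{24}t/m$. It remains to bound $F=E\setminus B(Z,39R)$.

\begin{claim}\label{clm: sparse}
We have $|F|\leq10t/m+|E|/2$.
\end{claim}

\begin{proof}
Let $z\in F$. The ball $B(z,39R)$ contains no leak, and it is either disjoint from $Y$ or contained in $Y$. In the first case, for each $u\in B(z,21R)$, the set $B^-(u,R)$ contains fewer than $\theta M$ members of $E$, by the definition of $Y$. In the second case, for each $y\in B(z,21R)$, the set $B^+(y,R)$ contains fewer than $\theta M$ members of $E$. To see this, choose $x\Rightarrow y$ and apply Claim~\ref{clm: forward} with $u=x$. In both cases, averaging gives
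\[
|E\cap B(z,20R)|\leq\theta M\beta(21R)/\nu\leq\theta RM.
\]

For $x\in V$, put $F_x=F\cap B(x,R)$ and $E_x=E\cap B(x,9R)$. If $F_x\neq\varnothing$, then $|F_x|\leq|E_x|\leq\theta RM$. Hence~\ref{T3} gives $e(F_x,E_x)\leq2\theta Rm|E_x|$ for every $x$. Summing over $x$ counts each link from $F$ to $E$ at least $\nu$ times, and each member of $E$ at most $R\nu$ times. Thus $e(F,E)\leq2\theta R^2m|E|$. The same bound holds for $e(E,F)$.

By~\ref{T2} and~\ref{T4}, each $z\in F\cap X$ sends at least $m/5$ links to $H$, and each $z\in F\setminus X$ receives at least $m/5$ links from $H$. Membership in $Y$ is constant on $B(z,8R)$. So each of these links either goes from $X$ to $H\setminus X$ or has its other end in $E$. Therefore $m|F|/5\leq2t+4\theta R^2m|E|$, which proves the claim.
\end{proof}

It follows that $|E|\leq20t/m+4R^{24}t/m$. Altogether, $|E|+|E'|+\rho|\partial Y|\leq R^{25}t/m=R^{-75}t$.
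\end{proof}

For $S\subseteq V$, let $\ex(S)$ be the number of walks of $\cP_J$ ending in $S$ minus the number starting in $S$. This function is additive. Its value on a single vertex lies in $\{-1,0,1\}$, and is nonzero only at $J$-ports in $H$.

\begin{lemma}\label{lem: excess}
Let $Y\subseteq V$, and let $E'$ be the set of hubs in $B(\partial Y,8R)$. Then $|\ex(Y)|\leq|E'|+O(\rho|\partial Y|)$.
\end{lemma}

\begin{proof}
For $a\in\mathcal A$, let $g_a\in\{0,1\}$ be a most frequent value of $\one_Y$ on $B(a,10s)$. Let $\mu_a$ be the number of vertices of this ball that take the other value. By Lemma~\ref{lem: iso}(b) and~\ref{S3},
\begin{equation}\label{eq: minority}
\frac1L\sum_{a\in\mathcal A}\mu_a=O\Bigl(\frac sL|\partial Y|\Bigr)=O(\rho|\partial Y|).
\end{equation}

Suppose that $z\in Q_a\setminus E'$ is a $J$-port with $\one_Y(z)\neq g_a$. Then all vertices of $B(z,R)$ are counted by $\mu_a$. By~\ref{T1} and double counting, there are at most $8\mu_a/L$ such ports. Hence $\ex(Y)$ differs from $\sum_ag_a\ex(Q_a)$ by at most $|E'|+8\sum_a\mu_a/L$.

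We have $\ex(Q_a)=\sum_{a'}\bigl(f(a',a)-f(a,a')\bigr)$. In the original probability space this has expectation zero, by equivariance and since $\ex(V)=0$. Consequently,
\[
\sum_ag_a\ex(Q_a)=\sum_{a,a'}(g_{a'}-g_a)\bigl(f(a,a')-\E f(a,a')\bigr).
\]
A term on the right vanishes unless $g_a\neq g_{a'}$ and an arc joins the two cells. In that case $B(a,s)$ lies in both $B(a,10s)$ and $B(a',10s)$, so $\mu_a+\mu_{a'}\geq\beta(s)$. Since $a$ is balanced, the term is at most $(\mu_a+\mu_{a'})/L$ in absolute value. Each cell occurs in $O(1)$ such terms, so~\eqref{eq: minority} completes the proof.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $G$ be the digraph on $H$ formed by the links. Consider a set $\varnothing\neq X\subsetneq H$, and take $t$, $Y$, $E$ and $E'$ from Lemma~\ref{lem: cut}. Every link between $X$ and $H\setminus X$, in either direction, has an end in $E\cup E'$. Indeed, if neither end is in $E$, then exactly one end is in $Y$, and the ends are at distance at most $8R$.

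The set $E\cup E'$ is nonempty. If $\partial Y\neq\varnothing$, this follows from~\ref{T1}. Otherwise $Y$ is $\varnothing$ or $V$, because $D$ is connected, and then $E\neq\varnothing$. Thus $t\geq R^{75}$. So the underlying multigraph of $G$ is $R^{75}$-edge-connected, and its maximum degree is at most $8R^{101}$ by~\ref{T2}. Deleting a nonempty set $S$ therefore leaves at most $8R^{26}|S|$ components. By Win's theorem, there is a set $T$ of links forming a spanning tree of maximum degree at most $R^{27}$.

Add to $G$ one arc for each walk of $\cP_J$, from its first vertex to its last. Declare these arcs and the links of $T$ mandatory. Hoffman's condition for $X$ says that $\ex(X)$ plus the number of links of $T$ entering $X$ is at most $t$. We have $\ex(X)\leq\ex(Y)+|E|$. By Lemmas~\ref{lem: excess} and~\ref{lem: cut}, the sum in question is at most
\[
|E|+|E'|+O(\rho|\partial Y|)+R^{27}(|E|+|E'|)\leq R^{28}\cdot R^{-75}t\leq t.
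\]
Hence some set of arcs containing the mandatory ones has equal in- and out-degrees. It is connected because it contains $T$, so it has a directed Euler tour.

We turn this tour into a closed walk in $D$. Replace each added arc by its walk from $\cP_J$. Whenever the tour passes through a hub between two links, use the corresponding transit road. Whenever it passes between a walk and a link, use the corresponding access road. It never passes directly between two walks, since no vertex is both a $J$-end and a $J$-start.

The result is a cyclic sequence of roads in which only consecutive roads share a terminal. All its ports and all its roads of level below $J$ are alive, and none of its hubs is faulty. So no two of its roads clash, and nonconsecutive roads are vertex-disjoint.

This closed walk alternates between members of $\cP_1$ and nonempty stretches of roads of positive level. The members of $\cP_1$ are disjoint directed paths, whose vertices are alive $0$-ports and $1$-ports. Different stretches are vertex-disjoint, and a stretch meets the members of $\cP_1$ only in its two ends. Replace each stretch by a directed path inside it with the same ends. We obtain a directed cycle through all alive ordinary vertices on the walks of $\cP_J$. By~\eqref{eq: count}, this proves the theorem with $c=\eta^2/3$.
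\end{proof}

\section{Concluding remarks}

We have made no attempt to optimize $c$. The threshold $d_0$ depends on the constants in Theorem~\ref{thm: TT}.

The main question left by this work is whether every connected vertex-transitive digraph of sufficiently large constant out-degree has a directed Hamilton cycle. Our argument discards the unused roads and the incomplete chains. To recover their vertices one would need an absorbing structure at every scale, and we do not know how to build one.

\vspace{0.25cm}
\noindent
{\bf Statement of AI use.}
The proofs and the text of this paper were produced by an AI model.

\end{document}
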